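# Exact Kang-Redner Exponent in Cluster-Cluster Aggregation below Two Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The small mass behavior of the average mass distribution $\bar P(m,t)$ of aggregating random walkers is determined in every spectral dimension $0<d<2$, without perturbation theory or a scaling hypothesis. It is proved that the density of clusters of mass at most $m$ is of order $m^{2/d}t^{-1-d/2}$ for $m\le t^{d/2}$. The Kang-Redner exponent is therefore exactly $e_{KR}=2-d$. On homogeneous lattices, $\bar P(m,t)/\bar P(1,t)$ is shown to converge for every $m$. For Lévy particles of index $2/d$ with Poisson initial data, the complete small mass profile is obtained: $\bar P(m,t)$ is asymptotically proportional to $t^{-1-d/2}\,\Gamma(m+2/d)/m!$, uniformly for $m\ll t^{d/2}$.

## I. Introduction

Below two dimensions, reacting particles build up correlations that rate equations do not describe. The resulting exponents are known mostly from exact solutions on the line and from expansions in $\epsilon=2-d$. In this paper we consider one such exponent and determine it rigorously for all $d<2$.

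In the cluster-cluster aggregation (CCA) model, particles perform random walks at a rate independent of their mass. When two of them meet they merge, and their masses add. Let $\bar P(m,t)$ be the density of clusters of mass $m$. On the basis of simulations, Kang and Redner [1] conjectured that $\bar P(m,t)=t^{-d}f(mt^{-d/2})$ with $f(x)\sim x^{(2-d)/d}$ at small $x$. Spouge's exact solution [2] confirms this in $d=1$, but it relies on the ordering of the particles. Krishnamurthy, Rajesh and Zaboronski [3] used the renormalization group to obtain

$$\bar P(m,t)\sim t^{-d}\left(\frac{m^{1/d}}{\sqrt t}\right)^{e_{KR}},\qquad e_{KR}=\epsilon+O(\epsilon^2),\tag{1}$$

and left open whether the higher orders vanish. Their later calculation [4], specialized to pure coagulation, gives $e_{KR}=\epsilon+O(\epsilon^3)$. Related test particle exponents are computed in [5].

The value $\epsilon$ also follows heuristically if one relates the monomer density to a derivative of the total density and assumes a scaling form with a pure power law at small argument. This is close to the reasoning in [3,4], and we claim no priority for it. The mass dependence is assumed in such an argument, and it is what has to be proved.

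Rigorous work has concentrated on the total density and on clusters of typical mass. Sawyer [6] and Bramson and Griffeath [7] treated $\mathbb Z^d$ using moments and duality with the voter model. Hermon, Li, Yao and Zhang [8] bounded the density on general graphs. Coalescing stable processes, which realize non-integer effective dimensions [9], are studied in [10–12]. In particular, [12] finds the asymptotic density of coalescing stable walks. We know of no earlier proof of the small mass law for $1<d<2$.

Here we prove that $e_{KR}=\epsilon$ on every lattice of spectral dimension $d<2$, including fractals. We then go beyond exponents. We show that the dependences on mass and time factorize, that the scaling function is asymptotic to a pure power at the origin, and that in the continuum the density of each mass is given by an explicit formula with one universal constant.

Section II defines the model and states the results. Section III introduces the dual process. The exponent is derived in Sec. IV and the factorization in Sec. V. Section VI treats Lévy flights. Section VII interprets the anomaly geometrically, and Sec. VIII lists open problems.

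## II. Constant kernel aggregation and statement of results

Let $V$ be a countably infinite set of sites, connected by symmetric jump rates $q(x,y)$ with $\sum_yq(x,y)\le1$. Initially every site holds one monomer. Merging is instantaneous, as in [1]. We write $p_t(x,y)$ for the transition probability of one walker and assume that, uniformly in $x$,

$$p_t(x,x)\asymp(1+t)^{-d/2},\qquad 0<d<2.\tag{2}$$

Here $\asymp$ means that the ratio is bounded above and below by positive constants. Throughout,

$$\alpha=2/d>1 .$$

The positive constants $c,C$ may change from line to line, and the exponent $\gamma>0$ may be decreased.

The Sierpinski gasket satisfies (2) with $d=2\ln3/\ln5$ [13]. We call the lattice *homogeneous* if $V$ is an abelian group, $q(x,y)=q(y-x)$ and $\sum_yq(y)=1$. The main homogeneous example is $V=\mathbb Z$ with

$$\psi(\theta)=\sum_yq(y)(1-\cos\theta y)\sim D|\theta|^\alpha\quad(\theta\to0),\qquad1<\alpha\le2 .\tag{3}$$

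This covers finite variance walks ($\alpha=2$) and Lévy flights with $q(y)\propto|y|^{-1-\alpha}$ ($\alpha<2$). Fourier inversion gives (2), and $d=2/\alpha$ takes every value in $[1,2)$.

Let $m_x(t)$ be the mass at $x$. For a finite set $U$ put

$$B(U)=\sum_{x\in U,\,y\notin U}q(x,y).$$

On a homogeneous lattice, $\bar P(m,t)=\Pr(m_0(t)=m)$. In general we average $\Pr(m_x(t)=m)$ over finite sets $\Lambda_n$ with $B(\Lambda_n)/|\Lambda_n|\to0$ and let $n\to\infty$, along a subsequence if necessary. Such sets exist by Cheeger's inequality, since (2) excludes a spectral gap. Define

$$Q(m,t)=\sum_{1\le k\le m}\bar P(k,t),\qquad\bar N(t)=\sum_{k\ge1}\bar P(k,t).$$

**Theorem 1.** *Under (2), for all integers $1\le m\le t^{d/2}$,*

$$Q(m,t)\asymp m^{2/d}\,t^{-1-d/2}.\tag{4}$$

Summing (1) over masses gives $m^{1+e_{KR}/d}\,t^{-d-e_{KR}/2}$. Each of the two exponents in (4) therefore gives $e_{KR}=2-d$.

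**Theorem 2.** *Assume (2) on a homogeneous lattice. There are numbers $a(m)\ge1$, with $S(m)=\sum_{k\le m}a(k)\asymp m^{2/d}$, such that for $1\le m\le t^{d/2}$,*

$$Q(m,t)=S(m)\,\bar P(1,t)\left[1+O\big((m/t^{d/2})^\gamma\big)\right].\tag{5}$$

*In particular, $\bar P(m,t)/\bar P(1,t)\to a(m)$ as $t\to\infty$ for every $m$.*

The last result also concerns the continuum model. There the monomers start from a Poisson process of density $n_0$ on $\mathbb R$. They move as symmetric stable processes with exponent $D|\theta|^\alpha$ and merge on meeting. The infinite system is specified by requiring that each finite subfamily evolve in this way [10,11].

**Theorem 3.** *Let $1\le d<2$ and $L=(Dt)^{d/2}$. There are a function $f$ and a constant $A>0$, both depending only on $d$, such that*

$$\big|f(x)-Ax^{(2-d)/d}\big|\le Cx^{(2-d)/d+\gamma}\qquad(x>0),\tag{6}$$

*and the following hold.*

*(a) On $\mathbb Z$, under (3), $L\,Q(xL,t)\to\int_0^xf$ as $t\to\infty$, for every $x>0$. If $m\to\infty$ and $m/L\to0$, then*

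$$Q(m,t)=(1+o(1))\,\frac{Ad}{2}\,m^{2/d}(Dt)^{-1-d/2}.\tag{7}$$

*(b) In the continuum model, uniformly in $m\ge1$, $n_0>0$ and $t>0$,*

$$\bar P(m,t)=\frac{A}{n_0^{2/d}(Dt)^{1+d/2}}\,\frac{\Gamma(m+2/d)}{m!}\left[1+O\!\left(\Big(\frac m{n_0L}\Big)^{\gamma}\right)\right].\tag{8}$$

For $1\ll m\ll n_0L$, Eq. (8) is the law (1) with $e_{KR}=\epsilon$. It also gives the ratios at small $m$. For example, the ratio of dimers to monomers tends to $1/2+1/d$.

## III. Dual description and moments of the mass

We use the standard graphical construction [7]. For each ordered pair $(x,y)$, draw arrows from $x$ to $y$ at the times of a Poisson process of rate $q(x,y)$. An arrow moves the contents of $x$ to $y$.

Fix a finite set $U$ at time $t$. Let $\xi^U_s$ be the set of sites at time $t-s$ whose paths end in $U$. As a function of $s$ this is the voter model, and it can be continued to all $s\ge0$. A site $x\notin\xi$ is added at rate $\sum_{y\in\xi}q(x,y)$. A site $x\in\xi$ is removed at rate $\sum_{y\notin\xi}q(x,y)$. The set $\xi^U_s$ is the disjoint union of the *families* $\xi^x_s$, $x\in U$. At each fixed $t$, the collections $(|\xi_t^x|)_x$ and $(m_x(t))_x$ have the same law.

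By the symmetry of $q$, the mass $M_s=|\xi_s|$ increases by one and decreases by one at the same rate $B(\xi_s)$. For nonempty $\xi_s$ this rate lies in $(0,M_s]$. Thus $M$ is a time change of simple random walk stopped at zero, and it visits every level below its starting point. Since $Em_x(t)=\sum_up_t(u,x)=1$, it is a martingale. We write $E_U$ and $\Pr_U$ for the process started from $U$.

**Lemma 1.** *Let $t\ge1$, $R=t^{d/2}$ and $m_x=m_x(t)$. There is $b\in(0,1)$ such that, uniformly in $x$,*

$$Em_x^2\asymp R,\qquad E[m_x;\,m_x\ge bR]\ge c,\qquad\Pr(m_x\ge bR)\ge c/R.\tag{9}$$

*For $x\ne y$ and nondecreasing $g\ge0$,*

$$E[m_x\,g(m_y)]\le E\,g(m_y).\tag{10}$$

The moment method is that of [6,7], and (10) is a variant of the correlation inequalities in [14,15].

*Proof.* Coalescing paths can be built from independent walks by letting each walk follow the first path of higher priority that it meets. Hence $Em_x^2$ is the sum over $u,v$ of the probability that independent walks from $u$ and $v$ meet by time $t$ and that the first ends at $x$. Counting measure is reversible, so reversing time gives

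$$Em_x^2=I_x:=\sum_v\Pr(\text{walks from $x$ and $v$ meet by time }t).$$

Summed over $v$, the mean time that these two walks spend together during $[0,s]$ is exactly $s$. After a meeting at $z$, their mean time together during a further period $t$ is $\int_0^tp_{2r}(z,z)\,dr\asymp t/R$. Taking $s=t$ and $s=2t$ gives $t\le CI_xt/R$ and $2t\ge cI_xt/R$. Thus $I_x\asymp R$.

For the third moment take three walks, with priorities in the order $u,v,w$. If all three end at $x$, then $v$ meets $u$. In addition, either $w$ meets $u$, or $w$ meets $v$ no later than $v$ first meets $u$.

Now reverse time, so that the walk $u$ starts at $x$. In each case one of $v,w$ meets $u$, and at that time or later the remaining walk meets one of these two. There are three such patterns. In each, stop at the first meeting and sum over the starting point of the remaining walk. Its position at the stopping time is distributed according to counting measure, so this sum is at most $\sup_zI_z$. It follows that

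$$Em_x^3\le3\Big(\sup_zI_z\Big)^2\le CR^2 .$$

The Paley-Zygmund inequality for the size-biased law of $m_x$ gives the second bound in (9). The third follows from the second by the Cauchy-Schwarz inequality.

For (10), condition on the path of a monomer $u$ that ends at $x$, and resample all arrows whose tails lie on this path. The new configuration has the original law and is independent of the path. Every path that ended at $y$ avoided the path of $u$ and is unchanged, so $m_y$ has not decreased. Therefore

$$E[g(m_y);\,u\text{ ends at }x]\le p_t(u,x)\,E\,g(m_y).$$

Summing over $u$ proves (10). ∎

## IV. Kang-Redner exponent from occupation times

Small clusters at late times correspond to dual sets that are about to die out. We therefore study the total time that the dual set spends at small mass:

$$\Theta_m=\int_0^\infty\mathbf 1\{1\le M_s\le m\}\,ds,\qquad h_m(U)=E_U\Theta_m .$$

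By the Markov property,

$$\int_t^\infty\Pr(1\le m_x(s)\le m)\,ds=E\,h_m(\xi^x_t).\tag{11}$$

**Lemma 2.** *For all finite $U$, $h_m(U)\le Cm^\alpha$. If $|U|\ge m$, then also $h_m(U)\ge cm^\alpha$.*

*Proof.* Choose $s$ with $bs^{d/2}=2m$. By (9),

$$E\min(m_x(s),m)\le1-\tfrac12E[m_x(s);\,m_x(s)\ge2m]\le1-c .$$

The function $\min(\cdot,m)$ is subadditive. Hence, for every $U$,

$$E_U\min(M_s,m)\le\min(|U|,m)-c\,|U|\,\mathbf 1\{|U|\le m\}.$$

With $u(t)=E_U\min(M_t,m)$, the Markov property gives

$$c\,E_U[M_t;\,M_t\le m]\le u(t)-u(t+s).$$

The integral of the right side over $t\ge0$ is at most $sm$. The mean time spent with $m/2<M\le m$ is thus at most $2s/c\le Cm^\alpha$. Summing over dyadic values of $m$ gives the upper bound.

For the lower bound, restart the process when it reaches the level $j=\lceil m/2\rceil$. By (10), distinct families have nonpositive covariance. Hence $\operatorname{Var}M_s\le Cjs^{d/2}$ for $s\ge1$, and Doob's inequality gives

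$$\Pr\Big(\sup_{r\le s}|M_r-j|\ge j\Big)\le Cs^{d/2}/j .$$

For large $m$ take $s=(j/2C)^\alpha$. With probability at least $1/2$, the mass then stays in $[1,m]$ throughout $[0,s]$. For bounded $m$ it suffices to note that a visit to level one lasts at least $1/2$ on average. ∎

We next bound the occupation probability $\rho_x(t)=\Pr(m_x(t)>0)$; compare [8]. It is the survival probability of $\xi^x$, so it is nonincreasing. Also $\Pr(m_x(s)>m)\le1/m$. Equation (11) and Lemma 2 therefore give

$$\rho_x(2t)\le\frac1t\int_t^{2t}\rho_x(s)\,ds\le\frac{Cm^\alpha}{t}\rho_x(t)+\frac1m .$$

For large $t$, take $m=\lfloor(t/4C)^{1/\alpha}\rfloor$. Then $\rho_x(2t)\le\rho_x(t)/4+C't^{-d/2}$. Since $2^{d/2}<2$, iteration shows that $t^{d/2}\rho_x(t)$ is bounded. Together with (9), this gives

$$\rho_x(t)\asymp t^{-d/2}\qquad(t\ge1),\tag{12}$$

uniformly in $x$.

*Proof of Theorem 1.* A cluster of mass at most $m$ at time $t+s$ contains a cluster of mass at most $m$ at time $t$. Hence $n_x(t)=\Pr(1\le m_x(t)\le m)$ satisfies

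$$n_x(t+s)\le\sum_yn_y(t)\,p_s(y,x).$$

Sum this over $x\in\Lambda_n$. The terms with $y\notin\Lambda_n$ contribute at most $sB(\Lambda_n)$, which is negligible compared with $|\Lambda_n|$. Thus $Q(m,t)$ is nonincreasing in $t$.

By (11), (12) and Lemma 2,

$$\tfrac t2\,Q(m,t)\le\int_{t/2}^tQ(m,s)\,ds\le Cm^\alpha t^{-d/2}.$$

For the lower bound suppose first that $m\le bt^{d/2}$. Subtracting (11) at time $Kt$ from (11) at time $t$, and using (9), we get

$$Kt\,Q(m,t)\ge\int_t^{Kt}Q(m,s)\,ds\ge m^\alpha t^{-d/2}\big(c-CK^{-d/2}\big).$$

A large fixed $K$ makes the bracket positive. For the remaining $m\le t^{d/2}$, use $Q(m,t)\ge Q(m,b^{-\alpha}t)$. ∎

## V. Factorization of the mass and time dependence

From now on the lattice is homogeneous. The *shape* of a set is its class under translations. Unless another starting set is indicated, $M_t=|\xi^0_t|$.

### A. Loss of memory

Let $\sigma_m$ be the first time at which the dual mass equals $m$.

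**Lemma 3.** *Let $|U|,|U'|\ge r\ge m$. The laws of the shape at time $\sigma_m$, for the processes started from $U$ and $U'$, are within total variation distance $C(m/r)^\gamma$. The probability that two or more of the families $\xi^x$, $x\in U$, are alive at time $\sigma_m$ is at most $C(m/r)^\gamma$.*

*Proof.* We use a Doeblin coupling on successive scales. Consider first one step, from $|U|=r=Kr'$ down to mass $r'$. Put $R=\ell r$ and $s=R^\alpha$. The large constants $\ell$ and $K$ are chosen below.

Define a measure on shapes by

$$\pi(\cdot)=r\Pr\big(\text{shape of }\xi_s^0\in\cdot\,,\ |\xi_s^0|\ge bR\big).$$

By (9), its total mass is at least $c_0/\ell$ for some $c_0>0$.

For $x\in U$, let $F_x$ be the event that $|\xi^x_s|\ge bR$, that all other families are extinct at time $s$, and that $\sigma_{r'}>s$. These events are disjoint. On $F_x$ we have $\xi_s^U=\xi_s^x$, so

$$\pi_U(\cdot):=\sum_{x\in U}\Pr(\text{shape of }\xi_s^U\in\cdot\,,\ F_x)\le\pi(\cdot).$$

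Two effects contribute to the missing mass. First, another family may survive. By (10) and (12),

$$\sum_{x\ne y\in U}\Pr\big(|\xi_s^x|\ge bR,\ \xi_s^y\ne\emptyset\big)\le\frac{r^2\bar N(s)}{bR}\le\frac C{\ell^2}.$$

Second, the mass may reach $r'$ and recover. By the martingale property,

$$\Pr{}_U(\sigma_{r'}\le s,\ M_s\ge bR)\le\frac{r'}{bR}=\frac1{bK\ell}.$$

Choose $\ell$ and then the integer $K$ so that these two bounds sum to at most $c_0/4\ell$.

For any two sets $U,U'$ of size $r$, the measures $\pi_U$ and $\pi_{U'}$ now have a common part of mass at least $\eta=c_0/2\ell$. On the events $F_x$ the time $\sigma_{r'}$ has not yet occurred. By the Markov property at time $s$, the laws of the shape at $\sigma_{r'}$ also have a common part of mass at least $\eta$. Moreover, with probability at least $\eta$, only one family is alive at $\sigma_{r'}$.

For general $r$, apply this step successively at the levels $K^jm,\dots,Km,m$, where $j=\lfloor\log_K(r/m)\rfloor$. Each step contracts total variation by the factor $1-\eta$. Each step also leaves a single family with conditional probability at least $\eta$. Both quantities in the lemma are thus at most $(1-\eta)^j$. ∎

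For $|U|\ge m$, no time is added to $\Theta_m$ before $\sigma_m$. Lemmas 2 and 3 therefore show that $S(m)=\lim_{|U|\to\infty}h_m(U)$ exists, and that

$$S(m)\asymp m^\alpha,\qquad|h_m(U)-S(m)|\le Cm^\alpha(m/|U|)^\gamma\quad(U\ne\emptyset).\tag{13}$$

For $|U|<m$ the last bound follows from Lemma 2 alone.

Put $S(0)=0$ and $a(m)=S(m)-S(m-1)$. This is the limiting mean time spent at mass $m$. Simple random walk started above $m$ visits $m$ on average $2m$ times before reaching zero. Each visit lasts at least $1/2m$ on average, so $a(m)\ge1$.

Take $\gamma<1$. Summing (4) over dyadic ranges of mass below $t^{d/2}$, and using (12) above that mass, gives

$$E[M_t^{-\gamma};\,M_t>0]\le Ct^{-(1+\gamma)d/2}.\tag{14}$$

Set $z=m/t^{d/2}$. Substituting (13) and (14) into (11) yields

$$\int_t^\infty Q(m,s)\,ds=S(m)\,\bar N(t)\,[1+O(z^\gamma)].\tag{15}$$

### B. The collision equation

To differentiate (15) we need regularity in time. Define a measure on pairs of nonempty sets by

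$$\nu_t=\sum_yq(y)\Pr\big((\xi_t^0,\xi_t^y)\in\cdot\,,\ \text{both nonempty}\big).$$

The set $\{0\}$ becomes empty at rate one and becomes $\{0,y\}$ at rate $q(y)$. Let $g$ be a bounded function of the shape with $g(\emptyset)=0$. The backward equation and translation invariance give

$$\frac d{dt}E\,g(\xi_t^0)=\int\big[g(U\cup U')-g(U)-g(U')\big]\,\nu_t(dU,dU').\tag{16}$$

Taking $g=1$ on nonempty sets shows that $\nu_t$ has total mass $-d\bar N/dt$. The dual set can die only from a singleton, and it does so at rate one. Hence

$$\nu_t(\text{all})=-\frac{d\bar N}{dt}=\bar P(1,t)=Q(1,t).\tag{17}$$

This function is nonincreasing and of order $t^{-1-d/2}$.

*Proof of Theorem 2.* Fix $t\ge1$ and $0<\delta\le1$, and let $g(U)=\Pr_U(M_t=1)$. Then $Eg(\xi_s^0)=\bar P(1,t+s)$ and $g(U)\le|U|\,\bar P(1,t)$.

Split $g$ according to whether $|U|\le k$ or $|U|>k$. Apply (16) and (17) to the first part, and the second moment bound in (9) to the second. This gives

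$$0\le\bar P(1,2t)-\bar P(1,2t+\delta t)\le\bar P(1,t)\left[3k\,\delta t\,\bar P(1,t)+Ct^{d/2}/k\right].$$

With $k=t^{d/2}/\sqrt\delta$, the bracket is $O(\sqrt\delta)$. Consequently, for large $t$ and small $\delta$,

$$\bar P(1,t')=\bar P(1,t)\,[1+O(\sqrt\delta)]\qquad\text{if }|t'-t|\le\delta t .$$

By monotonicity, $Q(m,t)$ lies between its averages over $[t,t+\delta t]$ and $[t-\delta t,t]$. By (15), (17) and $\bar N(t)\asymp t\bar P(1,t)$, both averages equal

$$S(m)\,\bar P(1,t)\,\big[1+O(\sqrt\delta)+O(z^\gamma/\delta)\big].$$

For small $z$, the choice $\delta=z^{2\gamma/3}$ proves (5) with exponent $\gamma/3$. For $z$ bounded away from zero, (5) follows from Theorem 1. ∎

We will also need to know that collisions rarely produce small clusters at late times. Write $W=|U|+|U'|$.

**Lemma 4.** *For every sufficiently small $\gamma>0$, all $m\ge1$ and all $t\ge2$,*

$$\int_t^\infty\nu_s(W\le m)\,ds\le Ct^{-d/2}\,(m/t^{d/2})^{\alpha+\gamma}.\tag{18}$$

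*Proof.* Condition on the two families at a time $t'\in[t/2,t]$, when their total mass is $W$. By Lemma 3, both are still alive when the total mass first becomes at most $m$ with probability at most $C(m/W)^\gamma$. By Lemma 2, the mean time subsequently spent at such masses is at most $Cm^\alpha$. The left side of (18) is therefore at most

$$Cm^{\alpha+\gamma}\int W^{-\gamma}\,d\nu_{t'} .$$

Take $g(U)=|U|^{-\gamma}$ in (16). Since $g(U)+g(U')-g(U\cup U')\ge W^{-\gamma}$, we obtain

$$\int_{t/2}^t dt'\int W^{-\gamma}\,d\nu_{t'}\le E[M_{t/2}^{-\gamma};\,M_{t/2}>0].$$

Averaging over $t'$ and using (14) and $t=(t^{d/2})^\alpha$ gives (18). ∎

## VI. Kang-Redner anomaly for Lévy flights

We now prove Theorem 3. Let $V=\mathbb Z$, assume (3), and put $L=(Dt)^{1/\alpha}$.

### A. The scaling limit

Convergence of coalescing walks to coalescing stable processes is studied in [12]. We need only a simple form of it, which we derive here.

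Measure space in units of $L$ and time in units of $t$. Each walk converges in the Skorokhod topology to the stable process with exponent $|\theta|^\alpha$. The first meeting time $\tau$ of two walks at separation $x$ satisfies

$$Ee^{-\lambda\tau/t}=\frac{G(x)}{G(0)},\qquad G(x)=\frac1{2\pi}\int_{-\pi}^\pi\frac{\cos(\theta x)\,d\theta}{\lambda/t+2\psi(\theta)} .$$

We have $\psi(\theta)\asymp|\theta|^\alpha$ on $[-\pi,\pi]$ and $\alpha>1$, so dominated convergence applies. When $x/L$ converges, $G(x)/G(0)$ tends to the corresponding ratio of resolvent densities for the difference $Z$ of two stable processes. That ratio is the Laplace transform of the first time $\tau_Z$ at which $Z$ hits zero [16, Chap. II].

In any joint subsequential limit $(Z,\tau^*)$, either $Z(\tau^*)$ or $Z(\tau^*-)$ vanishes. Almost surely $Z$ never jumps from zero, because it spends zero time there. Hence $\tau^*\ge\tau_Z$. The two times have the same law, so they are equal. Thus finitely many independent walks converge jointly with all their pairwise meeting times.

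The priority rule determines the clusters at time one from the order of these meeting times and of the time one itself. For distinct starting points there are almost surely no ties in the limit, since a stable process has a continuous distribution at any independent positive time. The probability that walkers from $0,\lfloor y_1L\rfloor,\dots,\lfloor y_kL\rfloor$ belong to one cluster therefore converges, for almost every $y$, to the corresponding probability $w_k(y)$ for stable particles.

Let $\hat M$ be the mass at time $t$ of the cluster containing the monomer from the origin. By translation invariance, $\Pr(\hat M=k)=k\bar P(k,t)$. Let $\hat M_K$ count only the monomers that started in $[-KL,KL]$. By bounded convergence, $\hat M_K/L$ converges in law to a variable $Y_K\in[0,2K]$ with

$$EY_K^k=\int_{[-K,K]^k}w_k(y)\,dy.\tag{19}$$

To remove the cutoff, take $\lambda=1$. Then

$$E(\hat M-\hat M_K)\le e\sum_{|x|>KL}G(x)/G(0).$$

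Here $G(0)\asymp t/L$, and $G/t$ is the law of the difference walk at an exponential time of mean $t$. This law is tight on the scale $L$. The right side is therefore at most a small multiple of $L$ when $K$ is large, uniformly for large $t$. Hence $\hat M/L$ converges in law to $Y=\lim_KY_K$, whose law depends only on $\alpha$.

Put $\mu(dx)=x^{-1}\Pr(Y\in dx)$ on $(0,\infty)$. We have $L\,Q(xL,t)\le Cx^\alpha$ by (4) and (12), and $L\Pr(M_t>xL)\le1/x$. Thus $Y>0$ almost surely, and

$$L\Pr(M_t/L\in dx)\to\mu(dx)\tag{20}$$

weakly, as finite measures on $(0,\infty)$. In particular $\bar N(t)\sim\kappa/L$, where $\kappa=\mu(0,\infty)$. The derivative in (17) is monotone, so the monotone density theorem gives

$$\bar P(1,t)\sim\frac{\kappa D}{\alpha L^{1+\alpha}}.\tag{21}$$

### B. The amplitude

Let $F(x)=\mu(0,x]$. Fix a small continuity point $x$ of $F$ and put $m=\lfloor xL\rfloor$ in (5). As $t$ grows, $m$ runs through all large integers. By (20) and (21), the upper and lower limits of $\kappa D\,S(m)/m^\alpha$ are both of the form

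$$\alpha x^{-\alpha}F(x)\,[1+O(x^\gamma)].$$

These limits do not depend on $x$, and they are positive and finite by (13). Letting $x\to0$ shows that they coincide. Calling their common value $A$, we obtain

$$S(m)\sim\frac A{\kappa D}\,m^\alpha,\qquad F(x)=\frac A\alpha\,x^\alpha\,[1+O(x^\gamma)].\tag{22}$$

The second formula extends to all small $x$ by monotonicity. It shows that $A$ depends only on $\alpha$. Equations (5), (21) and (22) prove (7).

### C. The scaling function

To differentiate $F$, we use the fact that in the limit a change of time is equivalent to a dilation of mass. Let $\phi\in C_c^1(0,x)$ with $0\le\phi\le1$. For $0\le i\le n$ set

$$\beta=2^{1/n},\qquad t_i=\beta^{\alpha i}t,\qquad\phi_i(k)=\phi(k/\beta^iL).$$

Each $\phi_i$ vanishes for $k>2xL$. Dropping the loss terms in (16) gives

$$E\phi_i(M_{t_{i+1}})-E\phi_i(M_{t_i})\le\int_{t_i}^{t_{i+1}}\nu_s(W\le2xL)\,ds .$$

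Sum over $i<n$, multiply by $L$, and let $t\to\infty$. By (18) and (20),

$$\Big(\sum_{i<n}\beta^{-i}\Big)\int\big[\beta^{-1}\phi(\beta y)-\phi(y)\big]\,\mu(dy)\le Cx^{\alpha+\gamma},$$

with $C$ independent of $n$ and $\phi$. As $n\to\infty$, the left side tends to $\frac12\int(y\phi'-\phi)\,d\mu$. Choosing $\phi(y)=y\chi(y)/x$, we find

$$\int y^2\chi'(y)\,\mu(dy)\le Cx^{1+\alpha+\gamma}\qquad\text{for all }\chi\in C_c^1(0,x),\ 0\le\chi\le1 .$$

Let $T$ be the distributional derivative of $y^2\mu(dy)$. The last bound says that $T(\chi)\ge-Cx^{1+\alpha+\gamma}\sup\chi$ for $\chi\ge0$ supported in $(0,x)$.

This forces $T$ to be a locally finite signed measure. Indeed, suppose $|\chi|\le1$ and $\chi_0$ is a cutoff equal to one on the support of $\chi$. Applying the bound to $\chi_0\pm\chi$ bounds $|T(\chi)|$ in terms of $\chi_0$ alone.

Hence $\mu$ has a density $f$ of locally bounded variation, which we take to be right continuous. It satisfies

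$$y_2^2f(y_2)\ge y_1^2f(y_1)-Cy_2^{1+\alpha+\gamma}\qquad(0<y_1<y_2).\tag{23}$$

In particular $F$ is continuous, so (20) completes the proof of part (a).

For $0<\delta\le1/2$, integrating (23) gives

$$\begin{aligned}F(x+\delta x)-F(x)&\ge\frac{\delta}{1+\delta}\big[xf(x)-Cx^{\alpha+\gamma}\big],\\F(x)-F(x-\delta x)&\le\frac{\delta}{1-\delta}\big[xf(x)+Cx^{\alpha+\gamma}\big].\end{aligned}$$

By (22), both left sides equal $A\delta x^\alpha[1+O(\delta+x^\gamma/\delta)]$ for small $x$. Taking $\delta=x^{\gamma/2}$ gives

$$f(x)=Ax^{\alpha-1}\,[1+O(x^{\gamma/2})]\qquad(x\to0).$$

Lemma 4, and hence (23), also holds with $\gamma/2$ in place of $\gamma$. The first inequality with $\delta=1/2$, together with $F\le\kappa$, then gives $f(x)\le C(x^{-1}+x^{\alpha-1+\gamma/2})$ for all $x$. These two estimates prove (6).

### D. Poisson initial conditions

In the continuum model, a typical monomer is represented by adding a point at the origin to the Poisson process. Let $J$ be the number of other monomers in its cluster at time $t$. Let $J_K$ count those that started in $[-KL,KL]$.

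By the Mecke formula for Poisson processes and stable scaling, the $k$th factorial moment of $J_K$ is $(n_0L)^k$ times the integral in (19). These moments determine the law of $J_K$, since it is dominated by a Poisson variable. Thus $J_K$ is Poisson with random mean $n_0LY_K$. Letting $K\to\infty$, we see that $J$ is Poisson with random mean $n_0LY$.

By stationarity, $m\bar P(m,t)=n_0\Pr(J=m-1)$. Since $Y$ has density $xf(x)$, we obtain the exact formula

$$\bar P(m,t)=\frac1L\int_0^\infty\frac{(n_0Lx)^m}{m!}\,e^{-n_0Lx}f(x)\,dx .$$

Now insert (6). The term $Ax^{\alpha-1}$ gives the leading expression in (8). The relative error is at most

$$C\,\frac{\Gamma(m+\alpha+\gamma)}{\Gamma(m+\alpha)}\,(n_0L)^{-\gamma}\le C'\Big(\frac m{n_0L}\Big)^\gamma .$$

This proves part (b) and completes the proof of Theorem 3. ∎

## VII. Kang-Redner anomaly and the boundary of the dual cluster

The factorization has a geometric meaning. A dual set coming down from a large size makes on average $2m$ visits to mass $m$, each of mean duration $1/2B$. Therefore

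$$a(m)=m\,\langle1/B\rangle_m,$$

where the average is over these visits. In mean field theory $B$ is proportional to $m$, and $a(m)$ is constant. Below two dimensions the boundary rate grows more slowly than the volume, so the dual set lingers at each mass. Theorem 2 says that $\langle1/B\rangle_m$ is of order $m^{2/d-2}$ after averaging over masses.

For nearest neighbor jumps on $\mathbb Z$, an interval stays an interval and has $B=1$. Thus $a(m)=m$, in agreement with [2]. With $D=1/2$ and $\bar N\sim(\pi t)^{-1/2}$ [7], Eq. (22) gives $A=1/(4\sqrt{2\pi})$ at $d=1$.

The sum over masses cannot be removed from Theorem 1 in general. Take the hierarchical group $V=\bigoplus_{j\ge1}\mathbb Z_2$. At a rate proportional to $2^{-\alpha j}$, let the walker add a uniformly chosen nonzero element of $\mathbb Z_2^j$. Fourier inversion gives

$$p_t(0,0)=\sum_{j\ge1}2^{-j}e^{-\lambda_jt},\qquad\lambda_j\asymp2^{-\alpha j},$$

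so (2) holds. Let $e_1$ generate the first factor. Every set of odd size splits some pair $\{x,x+e_1\}$, and hence has $B\ge q(e_1)$. It follows that $a(m)\le m/q(e_1)$ for odd $m$. When $d<1$, this is much smaller than $m^{2/d-1}$.

## VIII. Conclusion

We have proved that $e_{KR}=2-d$ for instantaneous aggregation in every spectral dimension $0<d<2$. The exponent therefore has no corrections of higher order in $\epsilon$. For Lévy flights with $1\le d<2$, we have proved the Kang-Redner form of the scaling function, with a universal amplitude and a power law error term. In the continuum we have found the asymptotic density of every small mass.

Several questions are not settled here. We have not treated finite reaction rates or the logarithmic law that [3] predicts at $d=2$. The amplitude $A$ is characterized by (22), but we have evaluated it only at $d=1$. For Lévy flights on $\mathbb Z$ we expect that $a(m)\sim(\alpha A/\kappa D)\,m^{\alpha-1}$, but we have proved only the summed version (22). Finally, the method depends on the dual mass being a martingale, and it does not directly extend to the mixed coagulation and annihilation model of [4].

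## References

[1] K. Kang and S. Redner, Phys. Rev. A **30**, 2833 (1984).

[2] J. L. Spouge, Phys. Rev. Lett. **60**, 871 (1988).

[3] S. Krishnamurthy, R. Rajesh and O. Zaboronski, Phys. Rev. E **66**, 066118 (2002); cond-mat/0209174.

[4] S. Krishnamurthy, R. Rajesh and O. Zaboronski, Phys. Rev. E **68**, 046103 (2003); cond-mat/0305691.

[5] R. Rajesh and O. Zaboronski, Phys. Rev. E **70**, 036111 (2004); cond-mat/0404025.

[6] S. Sawyer, J. Appl. Probab. **16**, 482 (1979).

[7] M. Bramson and D. Griffeath, Z. Wahrsch. Verw. Gebiete **53**, 183 (1980).

[8] J. Hermon, S. Li, D. Yao and L. Zhang, *Mean field behavior during the Big Bang regime for coalescing random walks*, arXiv:2105.11585.

[9] C. Connaughton and J. Harris, *Scaling properties of one-dimensional cluster-cluster aggregation with Lévy diffusion*, arXiv:1003.1310.

[10] P. Donnelly, S. N. Evans, K. Fleischmann, T. G. Kurtz and X. Zhou, Ann. Probab. **28**, 1063 (2000); math/9811066.

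[11] S. N. Evans, B. Morris and A. Sen, *Coalescing systems of non-Brownian particles*, arXiv:0912.0017.

[12] T. Mountford, K. Ravishankar and G. Valle, *A construction of the stable web*, arXiv:1803.06739.

[13] O. D. Jones, Stochastic Process. Appl. **61**, 45 (1996).

[14] R. Arratia, Ann. Probab. **9**, 909 (1981).

[15] J. van den Berg and H. Kesten, Ann. Probab. **28**, 303 (2000).

[16] J. Bertoin, *Lévy Processes* (Cambridge University Press, 1996).
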